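# The disordered pinning and copolymer transitions are of infinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the disordered pinning model has an essential singularity at its critical point whenever the quenched and annealed critical points differ. At distance $\varepsilon$ from criticality, it lies between $\exp(-C\varepsilon^{-2}\log(1/\varepsilon))$ and $\exp(-c\varepsilon^{-1/3})$. The same holds for the copolymer at a selective interface at every coupling, and for the discrete-time random walk pinning model in dimension $d\ge3$. This proves the conjecture that these transitions are of infinite order. The best previous upper bound was $C\varepsilon^2$. The proof does not require the value of the critical point.

## 1. Introduction

### 1.1 The models

Let $(\omega_n)_{n\in\mathbb Z}$ be i.i.d. A *weight system* is a family of positive random variables $w(a,b)$, indexed by integers $a<b$, where $w(a,b)$ is a function of $(\omega_{a+1},\dots,\omega_b)$ and this function depends only on $b-a$. Put $Z_{a,a}=1$ and

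$$Z_{a,b}=\sum_{k\ge1}\ \sum_{a=t_0<\dots<t_k=b}\ \prod_{i=1}^k w(t_{i-1},t_i),\qquad Z_n=Z_{0,n},\qquad F=\lim_{n\to\infty}\frac1n\log Z_n .$$

In the first two models below, $\omega_1$ is real and centred, with unit variance and all exponential moments. Also, $K$ is a probability on $\{1,2,\dots\}$ with

$$c\,n^{-1-\alpha}\le K(n)\le C\,n^{-1-\alpha},\qquad \alpha>0. \tag{1}$$

The simple random walk models have $\alpha=1/2$, after grouping the steps in pairs.

**Pinning (Poland–Scheraga, wetting).** For $\beta>0$,
$$w(a,b)=K(b-a)\,e^{\beta\omega_b+h}.$$

**Copolymer.** For $\lambda>0$,
$$w(a,b)=\tfrac12K(b-a)\Big(1+e^{-2\lambda\sum_{a<i\le b}(\omega_i+h)}\Big).$$

**Random walk pinning.** The $\omega_n$ are the steps of a simple random walk $Y$ on $\mathbb Z^d$, $d\ge3$, with transition probabilities $P_n$. We set $\alpha=d/2-1$ and
$$w(a,b)=e^hP_{b-a}(Y_b-Y_a).$$
This describes a second walk that receives the reward $\log(1+e^h)$ at each meeting with $Y$.

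In each model $F$ is a deterministic, nonnegative, convex function of $h$. There is a critical point $h_c$ such that $F>0$ exactly when $h>h_c$, or when $h<h_c$ for the copolymer. Let $f(\varepsilon)$ be the free energy at $h_c+\varepsilon$, or at $h_c-\varepsilon$ for the copolymer. The annealed critical point $h_a$ is defined by $\sum_n\mathbb E\,w(0,n)=1$.

### 1.2 Previous results

The question whether $h_c\neq h_a$ is well understood.

- For pinning with $K(n)=\varphi(n)n^{-1-\alpha}$ and $\varphi$ slowly varying, $h_c>h_a$ for all $\beta>0$ if and only if $\sum_n n^{2\alpha-2}\varphi(n)^{-2}=\infty$ ([BL18], after [AZ, DGLT, GLT]). This includes $K(n)\sim cn^{-1-\alpha}$ for every $\alpha\ge1/2$. For $\alpha<1/2$ and small $\beta$, one has $h_c=h_a$ and $f(\varepsilon)=\varepsilon^{1/\alpha+o(1)}$ [Al].
- For random walk pinning, $h_c>h_a$ when $d\ge4$ [BS] and when $d=3$ [BT].
- For the copolymer, put $h^{(q)}=(2\lambda q)^{-1}\log\mathbb E e^{-2\lambda q\omega_1}$. Bolthausen, den Hollander and Opoku [BHO] proved that if $K(n)=n^{-1-\alpha+o(1)}$ with $\alpha>0$, then for all $\lambda>0$
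$$h^{(1/(1+\alpha))}<h_c<h^{(1)}=h_a. \tag{2}$$

When $h_c\ne h_a$, the transition is conjectured to be of *infinite order*, meaning that $f$ vanishes faster than every power of $\varepsilon$. Tang and Chaté [TC] and Derrida and Retaux [DR] predict $f\approx\exp(-c\varepsilon^{-1/2})$ for pinning. Monthus [M00, M17] predicts $f\approx\exp(-c/\varepsilon)$ for the copolymer and for pinning. The problem is discussed in [CGT, BL18, BGL].

To our knowledge, the best rigorous result is the smoothing inequality $f(\varepsilon)\le C\varepsilon^2$ of Giacomin and Toninelli [GT]. It was generalized in [CH], and proved for continuous-time random walk pinning in [BL11]. We know of no quantitative lower bound on $f$ near $0$.

Infinite order has been proved for several related models:

- the Derrida–Retaux toy recursion, where $f=\exp(-\varepsilon^{-1/2+o(1)})$ [CDDHLS], and solvable variants of it [HMP, AHM];
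- the copolymer with $\alpha=0$, where $h_c$ is explicit [BGL];
- the directed polymer in dimension $d\ge3$, without a quantitative rate [La].

### 1.3 New results

Throughout, $\kappa=1/(1+\alpha)$.

**Theorem 1.** *Consider the pinning model with $h_c>h_a$, the copolymer with any $\lambda>0$, or the random walk pinning model with $d\ge3$. There are $c,C>0$ such that, for all small $\varepsilon>0$,*
$$\exp\big(-C\varepsilon^{-2}\log(1/\varepsilon)\big)\ \le\ f(\varepsilon)\ \le\ \exp\big(-c\,\varepsilon^{-1/3}\big).$$

In particular, the theorem applies to pinning and wetting of the simple random walk at every $\beta>0$. By [Al], the hypothesis $h_c>h_a$ cannot be dropped. We do not determine the exact power of $\varepsilon$ in the exponential: both predictions above lie between our bounds.

**Theorem 2.** *In the same models, at $h=h_c$, we have $\mathbb E Z_n^{\kappa}\le1$ for all $n$, while $\mathbb E Z_n^q$ grows exponentially for every $q>\kappa$. Moreover,*
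$$\mathbb P\Big(\sum_{n\ge0}Z_n>u\Big)\le Cu^{-\kappa}\qquad(u\ge1).$$

**Theorem 3.** *For the pinning model with $h_c>h_a$ and for the copolymer, replace (1) by the weaker condition $0<K(n)=n^{-1-\alpha+o(1)}$. Then $f(\varepsilon)=O(\varepsilon^k)$ for every $k$.*

### 1.4 Method and credit

Our argument has some features in common with the approach of Berger and Lacoin [BL25] to the critical point shift for random walk pinning. Following [BS], they write the model as a renewal process whose jumps carry random weights, independent on disjoint intervals. They read the effect of disorder from the environment biased by these weights. In their marginal case, they add up contributions from all scales.

They do this with the first moment, near the annealed critical point. We work with moments of order close to $\kappa$, at the quenched critical point. At that order every model is marginal, because each dyadic scale contributes a comparable amount to $\sum_nK(n)^\kappa$.

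A stopping argument shows that sums of partition functions are comparable to their largest term (Lemma 3). Summing over the scale of a jump then shows that the fractional susceptibility at length $e^t$ is at most $Ct^3$ (Lemma 4). Hence a perturbation of size $ct^{-3}$ cannot localize the polymer at that length (Lemma 5).

We use several known ideas. Lemma 2 is a version of the rare-stretch strategy of [BG, GT]. The finite-volume criterion in Section 5 is that of [DGLT]. Lemma 3 resembles Lenglart's domination inequality, and Lemma 5 resembles the Aizenman–Newman bound $\chi'\le C\chi^2$. The use of a critical moment exponent to perturb from an unknown critical point appears, for directed polymers, in [La], building on work of Junk and of Junk and Lacoin.

Apart from classical theorems, we use as black boxes only the strict inequalities between critical points quoted in Section 1.2.

## 2. A common framework

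Let $w_\varepsilon$, $\varepsilon\in\mathbb R$, be weight systems with $\mathbb E w_\varepsilon(0,n)\le C_\varepsilon^n$. Write $Z^\varepsilon$ and $f(\varepsilon)$ for their partition functions and free energy. **Quantities without $\varepsilon$ refer to $\varepsilon=0$.** We assume the following, for some $\theta\in(\kappa,1)$.

**(A1)** The map $\varepsilon\mapsto\log w_\varepsilon(a,b)$ is $C^1$, nondecreasing and convex. For some $a_*>0$, we have $\sum_n\mathbb E w_{-a_*}(0,n)\le1$.

**(A2)** The variables $D_n=\max\{0,-\log(n^{1+\alpha}w(0,n))\}$ are bounded in $L^2$.

**(A3)** We have $f(0)=0$, and $f(\varepsilon)>0$ for all $\varepsilon>0$.

**(A4)** For each $r\in(\theta,1]$ there is an $n$ with $\mathbb EZ_n^r>1$.

**(A5)** There are variables $0\le v_\varepsilon(a,b)\le w_\varepsilon(a,b)$, of the same form as a weight system but allowed to vanish, such that
$$w_\varepsilon(a,b)\le C(b-a)^{-1-\alpha}\,w_\varepsilon(b-1,b)+v_\varepsilon(a,b), \tag{3}$$
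$$\partial_\varepsilon w_\varepsilon(a,b)\le Cw_\varepsilon(a,b)+C(b-a)\,v_\varepsilon(a,b). \tag{4}$$
Moreover, for each compact $Q\subset(0,\theta)$ there are $C_Q,\varepsilon_Q>0$ such that
$$\mathbb E\,v_\varepsilon(0,n)^q\le C_Q\,n^{-3}\qquad(q\in Q,\ 0\le\varepsilon\le\varepsilon_Q). \tag{5}$$

In this range of $q$ and $\varepsilon$, (3) and (5) give
$$\mathbb E\,w_\varepsilon(0,n)^q\le C\,(n^{-q/\kappa}+n^{-3}). \tag{6}$$

We shall repeatedly use the inequality $(\sum x_i)^q\le\sum x_i^q$ for $q\le1$, the supermultiplicativity $Z_{a,c}\ge Z_{a,b}Z_{b,c}$, and the decomposition according to the jump that crosses a given edge:
$$Z_n=\sum_{0\le i\le x<j\le n}Z_i\,w(i,j)\,Z_{j,n}\qquad(0\le x<n). \tag{7}$$
For $\varepsilon\ge0$, Kingman's theorem shows that the limit defining $f(\varepsilon)$ exists almost surely and in $L^1$. It is nonnegative by (A2).

We now check the assumptions. In all three models, (A3) follows from the definition of $h_c$ and the continuity of $F$.

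**Pinning and random walk pinning.** Take $h=h_c+\varepsilon$, $v_\varepsilon=0$ and $a_*=h_c-h_a$. Then (A1), (4) and (5) are immediate.

For pinning, (A2) and (3) follow from (1). For random walk pinning, they follow from $w_\varepsilon(b-1,b)=e^h/(2d)$, from $\mathbb E|Y_n|^4\le Cn^2$, and from the standard bounds
$$cn^{-d/2}e^{-C|y|^2/n}\le P_n(y)\le Cn^{-d/2}\qquad\text{whenever }P_n(y)>0 .$$

Since $h_c>h_a$, we have $z:=\sum_{n\le n_0}\mathbb Ew(0,n)>1$ for some $n_0$. Then $\sum_{n\le kn_0}\mathbb EZ_n\ge z^k$ for every $k$, so $\mathbb EZ_n>1$ for some $n$. By continuity in the exponent, (A4) holds for $\theta$ close to $1$.

**Copolymer.** Take $h=h_c-\varepsilon$, $a_*=h^{(1)}-h_c$ and $v_\varepsilon(a,b)=w_\varepsilon(a,b)-K(b-a)/2$. Then (A1), (A2), (3) and (4) are immediate.

The function $q\mapsto h^{(q)}$ is continuous and strictly increasing. By (2), $h_c=h^{(\theta)}$ for some $\theta\in(\kappa,1)$. Now
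$$\mathbb E\,v_\varepsilon(0,n)^q=(K(n)/2)^q\exp\big(2\lambda qn\,(h^{(q)}-h^{(\theta)}+\varepsilon)\big).$$
This gives (5). Since $Z_n\ge v(0,n)$, it also gives (A4).

It therefore suffices to prove Theorems 1 and 2 under (A1)–(A5).

## 3. Five lemmas

Define
$$m_n(q)=\mathbb EZ_n^q,\qquad \chi_N(q)=\sum_{n=0}^Nm_n(q),$$
$$H_N=\max_{0\le n\le N}Z_{0,n},\qquad \widetilde H_N=\max_{0\le n\le N}Z_{-n,0},\qquad b_N(q)=\max\{\mathbb EH_N^q,\ \mathbb E\widetilde H_N^q\}.$$
Note that $m_{n+k}\ge m_nm_k$ and $b_N\ge1$.

**Lemma 1 (maximal inequality).** *For $u>1$, $q\in(0,1]$ and $k,N\ge1$,*
$$\mathbb P(H_N\ge u)\le u^{-q}\,\chi_{kN}(q)^{1/k}.$$
*The same bound holds for $\widetilde H_N$.*

*Proof.* Let $\sigma_0=0$. Let $\sigma_{j+1}$ be the first $n\in(\sigma_j,\sigma_j+N]$ with $Z_{\sigma_j,n}\ge u$, if there is one. After a stopping time, the environment is an independent copy of the original one. So $\sigma_k$ exists with probability $\mathbb P(H_N\ge u)^k$.

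On that event $H_{kN}\ge u^k$. A union bound and Markov's inequality give
$$\mathbb P(H_N\ge u)^k\le u^{-kq}\chi_{kN}(q).$$
For $\widetilde H_N$, read the environment from right to left, and note that $Z_{-n,0}$ has the law of $Z_n$. ∎

**Lemma 2 (rare stretches).** *There is $C_1$ such that for $\varepsilon\ge0$, $u>1$ and $N\ge1$,*
$$\mathbb P(H_N^\varepsilon\ge u)\le N\big(C_1u^{-\kappa}+f(\varepsilon)\big).$$

*Proof.* Call the left side $\delta$, and assume $\delta>0$. Let $J$ be the first $k\ge1$ such that $Z^\varepsilon_{kN,kN+n}\ge u$ for some $n\le N$. Let $\rho=JN+n$, with the smallest such $n$. Then $J$ is geometric with mean $1/\delta$, and $\rho$ is a stopping time with $\mathbb E\rho\le2N/\delta$.

By jumping directly from $0$ to $JN$, and using $w_\varepsilon\ge w$, we get
$$\log Z^\varepsilon_\rho\ \ge\ X:=\log u-(1+\alpha)\log(JN)-D_{JN}.$$
The variable $D_{kN}\mathbf 1_{J\ge k}$ depends only on $\omega_1,\dots,\omega_{kN}$. With $D=\sup_n\|D_n\|_2$, the Cauchy–Schwarz inequality gives
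$$\mathbb ED_{JN}=\delta\sum_{k\ge1}\mathbb E[D_{kN}\mathbf 1_{J\ge k}]\le\frac{\delta D}{1-\sqrt{1-\delta}}\le2D .$$
By Jensen's inequality, $\mathbb EX\ge\log u-(1+\alpha)\log(N/\delta)-2D$.

Restart the construction at $\rho$ and iterate. The cycles are i.i.d., so supermultiplicativity and the law of large numbers give $f(\varepsilon)\ge\mathbb EX/\mathbb E\rho$.

Take $C_1=e^{\kappa(2D+2)}$. If $\delta\ge C_1Nu^{-\kappa}$, then $\mathbb EX\ge2$, and hence $\delta\le Nf(\varepsilon)$. ∎

At $\varepsilon=0$, Lemma 2 gives $m_n(q)\le C_qn$ for $q<\kappa$ and $n\ge1$. Since $m_n^k\le m_{kn}$ for every $k$, it follows that $m_n(q)\le1$. By Jensen's inequality, continuity in $q$ and (A4),
$$\{q\in(0,1]:\ m_n(q)\le1\text{ for all }n\}=(0,p]\qquad\text{for some }p\in[\kappa,\theta]. \tag{8}$$
This defines $p$. Letting $k\to\infty$ in Lemma 1, we obtain for all $N$
$$\mathbb P(H_N\ge u)\le u^{-p},\qquad \mathbb P(\widetilde H_N\ge u)\le u^{-p},\qquad b_N(q)\le\frac p{p-q}\quad(0<q<p). \tag{9}$$

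The next lemma uses the relevance of disorder, through the fact that $p<1$.

**Lemma 3 (sums are comparable to maxima).** *Fix $r\in(p,1]$ and let $V_N=\sum_{n=0}^NZ_n^r$. There is $C_r$ such that for all $N$, $y>0$ and $0<q<r$,*
$$\mathbb P(V_N>y)\le\frac{C_r}y\,\mathbb E[H_N^r\wedge y],\qquad \mathbb EV_N^{q/r}\le\frac{C_r}{1-q/r}\,\mathbb EH_N^q. \tag{10}$$
*The same holds for $\sum_{n=0}^NZ_{-n,0}^r$, with $\widetilde H_N$ in place of $H_N$.*

*Proof.* Since $r>p$, there are $n_0$ and $M$ such that $\zeta_n=Z_{n,n+n_0}^r\wedge M$ has mean $1+\delta>1$. Put
$$T=\{0\le n\le N:\ H_n^r\le y\},\qquad S=\mathbb E\sum_{n\in T}Z_n^r<\infty .$$
The variable $\zeta_n$ is independent of $Z_n^r\mathbf 1_{n\in T}$, and $Z_n^r\zeta_n\le Z_{n+n_0}^r$.

The set $T$ is an interval, so $n+n_0\in T$ for all but at most $n_0$ elements $n$ of $T$. For each exceptional $n$ we have $Z_n^r\zeta_n\le M(H_N^r\wedge y)$. Therefore
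$$(1+\delta)S=\mathbb E\sum_{n\in T}Z_n^r\zeta_n\le S+n_0M\,\mathbb E[H_N^r\wedge y].$$
Since $\mathbb P(V_N>y)\le\mathbb P(H_N^r>y)+S/y$, the first bound follows with $C_r=1+n_0M/\delta$.

For the second bound, put $\gamma=q/r$ and integrate the first against $\gamma y^{\gamma-1}dy$, using
$$\int_0^\infty\gamma y^{\gamma-2}(x\wedge y)\,dy=\frac{x^\gamma}{1-\gamma}.$$
The backward statement has the same proof, with $\zeta_n=Z^r_{-n-n_0,-n}\wedge M$. ∎

**Lemma 4 (sum over scales).** *Fix $r\in(p,1]$ and a compact set $Q\subset[r/2,\ r\wedge\theta)$. There is $C$ such that for $q\in Q$ and $N\ge1$,*
$$\chi_N(q)\le C\,b_N(q)^2\sum_{\ell<2N}\ell^{\,1-q/\kappa},$$
*where $\ell$ runs over $1,2,4,8,\dots$.*

*Proof.* For integers $x\ge0$, let $I_\ell(x)=(x-\ell,x]\cap\{0,\dots,N\}$ and
$$g_\ell(x)=\mathbb E\Big(\sum_{i\in I_\ell(x)}Z_i\Big)^q,\qquad \widetilde g_\ell(x)=\mathbb E\Big(\sum_{k\in I_\ell(x)}Z_{-k,0}\Big)^q .$$

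*Step 1: square summability.* Since $r\le1$ and $2q/r\ge1$,
$$\Big(\sum_{i\in I_\ell(x)}Z_i\Big)^{2q}\le\Big(\sum_{i\in I_\ell(x)}Z_i^r\Big)^{2q/r}\le V_N^{2q/r-1}\sum_{i\in I_\ell(x)}Z_i^r .$$
Each $i$ belongs to $\ell$ of the sets $I_\ell(x)$. So the sum of the left side over $x$ is at most $\ell V_N^{2q/r}$. Minkowski's inequality and Lemma 3 give
$$\|g_\ell\|_2\le\sqrt\ell\ \mathbb EV_N^{q/r}\le C\sqrt\ell\ b_N(q), \tag{11}$$
where $\|g\|_2^2=\sum_{x\ge0}g(x)^2$. The same bound holds for $\widetilde g_\ell$.

*Step 2: cutting at an edge.* Let $0\le x<n\le N$ and $y=n-x$. Insert (3) into (7), and use $w(j-1,j)Z_{j,n}\le Z_{j-1,n}$. If $\ell/2<j-i\le\ell$, then $\ell<2N$, $i\in I_\ell(x)$ and $n-j+1\in I_\ell(y)$. Hence
$$Z_n\le C\sum_{\ell<2N}\ell^{-1/\kappa}\Big(\sum_{i\in I_\ell(x)}Z_i\Big)\Big(\sum_{k\in I_\ell(y)}Z_{n-k,n}\Big)+\sum_{0\le i\le x<j\le n}Z_i\,v(i,j)\,Z_{j,n}.$$
The first bracket depends on $\omega_1,\dots,\omega_x$, and the second on $\omega_{x+1},\dots,\omega_n$. Taking $q$-th moments gives
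$$m_n\le C\sum_{\ell<2N}\ell^{-q/\kappa}g_\ell(x)\,\widetilde g_\ell(y)+\sum_{0\le i\le x<j\le n}m_i\,\mathbb E[v(i,j)^q]\,m_{n-j}.$$

*Step 3: averaging over the edge.* Average over $x\in\{0,\dots,n-1\}$, and then sum over $1\le n\le N$. A jump of length $s$ crosses $s$ edges, so
$$\chi_N(q)\le1+C\sum_{\ell<2N}\ell^{-q/\kappa}\sum_{x\ge0,\,y\ge1}\frac{g_\ell(x)\,\widetilde g_\ell(y)}{x+y}+\sum_{s\ge1}s\,\mathbb E[v(0,s)^q]\sum_{i,k\ge0}\frac{g_1(i)\,g_1(k)}{i+k+s}.$$
Hilbert's inequality states that
$$\sum_{x,y\ge0}\frac{g(x)\,\widetilde g(y)}{x+y+1}\le\pi\|g\|_2\|\widetilde g\|_2 .$$
With (11), it bounds the first double sum by $C\ell\,b_N(q)^2$ and the second by $Cb_N(q)^2$. The sum over $s$ converges by (5). ∎

**Lemma 5 (perturbation).** *For each compact $Q\subset(0,\theta)$ there is $c_Q>0$ with the following property. If $q\in Q$, $\mu\ge0$, $\varepsilon>0$ and*
$$\varepsilon\sum_{n\ge0}e^{-\mu n}m_n(q)\le c_Q,$$
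*then $f(\varepsilon)\le\mu/q$.*

*Proof.* By (4), and since $\sum_{i<j}Z^\varepsilon_iw_\varepsilon(i,j)=Z_j^\varepsilon$,
$$\partial_\varepsilon Z^\varepsilon_n\le C\sum_{j=1}^nZ^\varepsilon_jZ^\varepsilon_{j,n}+C\sum_{0\le i<j\le n}(j-i)\,Z^\varepsilon_i\,v_\varepsilon(i,j)\,Z^\varepsilon_{j,n}.$$
Each of the products $z=Z^\varepsilon_jZ^\varepsilon_{j,n}$ and $z=Z^\varepsilon_iv_\varepsilon(i,j)Z^\varepsilon_{j,n}$ is at most $Z^\varepsilon_n$. It therefore satisfies $(Z^\varepsilon_n)^{q-1}z\le z^q$. Thus
$$0\le\partial_\varepsilon(Z^\varepsilon_n)^q\le C\sum_j(Z^\varepsilon_jZ^\varepsilon_{j,n})^q+C\sum_{i<j}(j-i)\big(Z^\varepsilon_iv_\varepsilon(i,j)Z^\varepsilon_{j,n}\big)^q .$$

Let $G_N(\varepsilon)=\sum_{n\le N}e^{-\mu n}\mathbb E(Z_n^\varepsilon)^q\ge1$. By Tonelli's theorem, $G_N$ is absolutely continuous. By independence and (5), $G_N'\le C'G_N^2$ almost everywhere on $[0,\varepsilon_Q]$, where $C'$ does not depend on $N$, $\mu$ or $q\in Q$. So on this interval
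$$1/G_N(\varepsilon)\ge1/G_N(0)-C'\varepsilon .$$
With $c_Q=\min\{\varepsilon_Q,1/(2C')\}$, the hypothesis gives $\sup_NG_N(\varepsilon)<\infty$. Finally, by Jensen's inequality,
$$q\,\mathbb E\log Z_n^\varepsilon\le\log\mathbb E(Z_n^\varepsilon)^q\le\mu n+O(1).\qquad∎$$

Taking $\mu=0$ and using (A3), we obtain
$$\chi_\infty(q)=\infty\qquad\text{for every }q\in(0,\theta). \tag{12}$$

## 4. The critical moment and the upper bound

**Proof of Theorem 2.** We show that $p=\kappa$. Suppose instead that $p>\kappa$. Choose $r\in(p,\min\{1,2p\})$ and then $q\in(\max\{\kappa,r/2\},p)$. By (9), $b_N(q)$ is bounded in $N$. Since $q>\kappa$, the dyadic sum in Lemma 4 is also bounded. Thus $\chi_\infty(q)<\infty$, which contradicts (12).

So $p=\kappa$, and $m_n(\kappa)\le1$ for all $n$. For $q>\kappa$, some $m_n(q)$ exceeds $1$, and supermultiplicativity gives exponential growth. Finally, (9) and Lemma 3 with $r=1$ give
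$$\mathbb P\Big(\sum_{n\le N}Z_n>u\Big)\le\frac Cu\int_0^uy^{-\kappa}dy\le C'u^{-\kappa},$$
uniformly in $N$. ∎

From now on, fix $r\in(\kappa,\min\{1,2\kappa\})$ and a compact neighbourhood $Q$ of $\kappa$ contained in $(r/2,\ r\wedge\theta)$. Lemmas 4 and 5 hold with uniform constants on $Q$.

**Proof of the upper bound in Theorem 1.** Let $t$ be large and put $q=\kappa(1-1/t)\in Q$. By (9), $b_N(q)\le t$. Lemma 4 gives
$$\chi_N(q)\le Ct^2\,\frac{(2N+2)^{1/t}}{1-2^{-1/t}}\le C't^3(N+1)^{1/t}\qquad(N\ge0).$$
Take $\mu=e^{-t}$. Summation by parts and Jensen's inequality for the geometric law give
$$\sum_{n\ge0}e^{-\mu n}m_n(q)=\sum_{N\ge0}(1-e^{-\mu})e^{-\mu N}\chi_N(q)\le C't^3(1+1/\mu)^{1/t}\le C''t^3 .$$
Apply Lemma 5 with $t=(c_Q/(C''\varepsilon))^{1/3}$. It yields $f(\varepsilon)\le e^{-t}/q\le\exp(-c\varepsilon^{-1/3})$ for small $\varepsilon$. ∎

## 5. The lower bound

We first bound $\chi_N(\kappa+\eta)$ from below at criticality. We then show that this bound would fail if $f(\varepsilon)$ were too small.

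**Step 1: a finite-volume criterion.** We claim that for small $\eta>0$ and all $N\ge1$,
$$\chi_N(\kappa+\eta)\ge c\,\eta\,N^{\eta/\kappa}. \tag{13}$$
Let $q=\kappa+\eta$ and
$$\Gamma_x=\sum_{0\le i\le x<j}m_i(q)\,\mathbb E\,w(i,j)^q .$$
By (7), $\chi_M(q)\le\chi_x(q)+\Gamma_x\,\chi_M(q)$ for every $M>x$. So (12) forces $\Gamma_x\ge1$ for every $x$. On the other hand, (6) gives
$$\Gamma_x\le\frac C\eta\sum_{i\le x}m_i(q)\,(x+1-i)^{-\eta/\kappa}.$$
Summing over $0\le x<N$ gives $N\le C\eta^{-1}N^{1-\eta/\kappa}\chi_N(q)$, which is (13).

**Step 2: parameters.** Fix $\theta'\in(\kappa,\theta)$ and put $B=2/(\theta'-\kappa)$. For small $\varepsilon$, set
$$\eta=\frac{\kappa(1-\kappa)}{4a_*}\,\varepsilon,\qquad q_1=\kappa-\eta,\qquad N=\lceil\eta^{-5/\eta}\rceil,\qquad L=N^2,\qquad u=L^{5/\eta}.$$
Since $\log u\le C\varepsilon^{-2}\log(1/\varepsilon)$, it suffices to derive a contradiction from
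$$f(\varepsilon)\le u^{-B-2}. \tag{14}$$

**Step 3: a moment bound at $\varepsilon$.** Let $\sigma=\inf\{n:Z_n^\varepsilon\ge u\}$. If $n\ge\sigma$, apply (7) with $x=\sigma-1$. In all cases we get
$$(Z_n^\varepsilon)^{q_1}\le u+\sum_{0\le i<j\le n}U_{ij}\,(Z^\varepsilon_{j,n})^{q_1},\qquad U_{ij}=\big(Z_i^\varepsilon w_\varepsilon(i,j)\big)^{q_1}\mathbf 1_{i<\sigma\le j}.$$
Here $U_{ij}$ is independent of $Z^\varepsilon_{j,n}$. Therefore
$$\chi^\varepsilon_L(q_1)\le(L+1)u+\chi_L^\varepsilon(q_1)\sum_{0\le i<j\le L}\mathbb EU_{ij}. \tag{15}$$

On the event $\{i<\sigma\le j\}$, with $j\le L$, we have $Z_i^\varepsilon<u\le H_L^\varepsilon$ and $Z_i^\varepsilon w_\varepsilon(i,j)\le Z_j^\varepsilon\le H_L^\varepsilon$. Splitting according to whether $w_\varepsilon(i,j)\le u^B$ gives
$$\mathbb EU_{ij}\le\mathbb E\big[(H_L^\varepsilon\wedge u^{B+1})^{q_1};\,H_L^\varepsilon\ge u\big]+u\,\mathbb E\big[w_\varepsilon(i,j)^{q_1};\,w_\varepsilon(i,j)>u^B\big].$$
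By (6) with exponent $\theta'$, the second term is at most $Cu^{1-B(\theta'-q_1)}\le C/u$. The first term equals
$$u^{q_1}\mathbb P(H_L^\varepsilon\ge u)+\int_u^{u^{B+1}}q_1y^{q_1-1}\,\mathbb P(H_L^\varepsilon\ge y)\,dy .$$
By Lemma 2, this is at most $C_1L\eta^{-1}u^{-\eta}+Lf(\varepsilon)u^{B+1}$.

Now use $u^{-\eta}=L^{-5}$, $\eta^{-1}\le L$ and (14). We obtain $\mathbb EU_{ij}\le CL^{-3}$. For small $\varepsilon$, the sum in (15) is therefore at most $1/2$. Since $\chi_L^\varepsilon(q_1)$ is finite,
$$\chi_L^\varepsilon(q_1)\le4Lu. \tag{16}$$

**Step 4: interpolation back to criticality.** Put $\gamma=\varepsilon/(a_*+\varepsilon)$, so that $(1-\gamma)\varepsilon-\gamma a_*=0$. By (A1), $Z_n^\varepsilon$ is log-convex in $\varepsilon$. Hence
$$Z_n\le(Z_n^\varepsilon)^{1-\gamma}(Z_n^{-a_*})^\gamma .$$
Also by (A1), $\mathbb EZ_n^{-a_*}$ is the probability that a possibly terminating renewal process visits $n$. It is therefore at most $1$.

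Define $q_2$ by $1/q_2=(1-\gamma)/q_1+\gamma$. Hölder's inequality and (16) give $m_n(q_2)\le4Lu$ for $n\le L$. Since $\gamma q_1(1-q_1)\sim4\eta$ as $\varepsilon\to0$, for small $\varepsilon$ we have
$$q_2=\frac{q_1}{1-\gamma(1-q_1)}\ge q_1+\gamma q_1(1-q_1)\ge\kappa+2\eta .$$
By Jensen's inequality, $\chi_L(\kappa+2\eta)\le8L^2u$. For small $\varepsilon$, this is at most $2^N$.

Lemma 1 with $k=N$ now gives $\mathbb P(H_N\ge y)\le2y^{-\kappa-2\eta}$ for $y>1$, and likewise for $\widetilde H_N$. Thus $b_N(\kappa+\eta)\le1+2/\eta$. By Lemma 4,
$$\chi_N(\kappa+\eta)\le C\eta^{-2}\sum_{k\ge0}2^{-k\eta/\kappa}\le C'\eta^{-3}.$$
But (13) and the choice of $N$ give $\chi_N(\kappa+\eta)\ge c\eta^{-4}$. This is a contradiction for small $\varepsilon$. So (14) fails, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 3

For every small $\delta>0$, assumption (A2) holds with $\alpha+\delta$ in place of $\alpha$, and (3) holds with $\alpha-\delta$. The other assumptions are checked as before. Lemmas 1, 3 and 5 are unchanged.

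Lemma 2 holds with the exponent $1/(1+\alpha+\delta)$. Since $\delta$ is arbitrary, (8) and (9) still hold. Lemma 4 holds with the summand $\ell^{1-q/\kappa+\delta}$ and a constant depending on $\delta$. Taking $\delta<q/\kappa-1$ in the proof of Theorem 2, we again obtain $p=\kappa$.

Now fix a small $\delta$ and put $q=\kappa(1-\delta)$. Lemma 4 gives $\chi_N(q)\le C_\delta(N+1)^{2\delta}$. Hence $\sum_ne^{-\mu n}m_n(q)\le C'_\delta\,\mu^{-2\delta}$ for $0<\mu\le1$. Lemma 5 then gives $f(\varepsilon)\le C''_\delta\,\varepsilon^{1/(2\delta)}$ for small $\varepsilon$. Since $\delta$ is arbitrary, the theorem follows. ∎
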